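\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\Sp}{\overline{\mathcal{S}}}
\newcommand{\Wb}{\overline{\mathscr{W}}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\lt}{\mathrm{lt}}
\newcommand{\Lef}{\mathbb{L}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
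\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Mirror symmetry for virtual cycles of invertible singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift Landau-Ginzburg mirror symmetry from intersection numbers to algebraic cycles. For every invertible polynomial $W$, the algebraic FJRW classes of $(W,G_W)$, in all genera and all sectors, equal the Saito-Givental classes of $W^T$ in the Chow ring of the moduli space of stable curves. We also treat the virtual cycle on the moduli space of $W$-curves, before it is pushed forward. For a Fermat or loop polynomial it is the only homogeneous solution of the unit and gluing axioms whose genus zero part is the Frobenius manifold of $W^T$. For a chain polynomial the same holds over curves of compact type. This reaches theories with non-maximal symmetry groups, which need not be semisimple. The proof turns the relations of the Brieskorn lattice into identities between cycles, and solves them using relative Chow motives.
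\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry between Landau-Ginzburg (LG) models compares two theories of singularities. The input is an \emph{invertible} polynomial together with its Berglund-H\"ubsch transpose \cite{BH},
$$W=\sum_{i=1}^n\prod_{j=1}^n x_j^{a_{ij}},\qquad W^T=\sum_{j=1}^n\prod_{i=1}^n y_i^{a_{ij}}.$$
By \cite{KS}, such a $W$ is a sum, in disjoint sets of variables, of \emph{atomic} polynomials: Fermat $x^a$, chain $x_1^{a_1}x_2+\dots+x_{m-1}^{a_{m-1}}x_m+x_m^{a_m}$, and loop $x_1^{a_1}x_2+\dots+x_m^{a_m}x_1$, with $a,a_i\geq2$. We write $G_W$ for the group of diagonal symmetries of $W$.

The A-model is the theory of Fan, Jarvis, Ruan and Witten (FJRW) \cite{FJR}. Since we deal with algebraic cycles, we use its algebraic construction by Polishchuk and Vaintrob \cite{PV}. It has three layers, each obtained from the one before by forgetting information:
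\begin{itemize}
\item the \emph{virtual cycle} $\vc_g$ on the moduli space $\Wb_{g,k}$ of $W$-curves;
\item its push-forward $\Lambda^W_{g,k}$ to the Chow ring $\CH^*(\M_{g,k})$;
\item the cohomology class of $\Lambda^W_{g,k}$ and its integrals, collected in the potential $\mathscr A^{\rm FJRW}_W$.
\end{itemize}
The B-model begins with the Frobenius manifold of a primitive form of $W^T$ \cite{Sa}. Givental's sum over graphs \cite{Gi1}, continued from the semisimple points to the origin, gives classes $\Lambda^{\rm SG}_{g,k}$ and the Saito-Givental potential $\mathscr A^{\rm SG}_{W^T}$.

The LG-LG mirror conjecture \cite{CR} concerns the last layer: it asserts that $\mathscr A^{\rm FJRW}_W=\mathscr A^{\rm SG}_{W^T}$, through the mirror map introduced by Krawitz \cite{Kr}. After the simple and simple elliptic cases, Li, Li, Saito and Shen \cite{LLSS} proved it for the $14$ exceptional unimodular singularities. He, Li, Shen and Webb \cite{HLSW} proved it for invertible polynomials without chain variables of weight $\frac12$. He, Polishchuk, Shen and Vaintrob \cite{HPSV} proved it for the algebraic theory of every invertible polynomial. For non-maximal groups there are recent results on $ADE$ singularities \cite{Ba} and on $x^p+y^q$ \cite{Orb}.

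The proofs in \cite{LLSS,HLSW,HPSV} reach higher genus through Teleman's theorem \cite{Te}, which does not see the first two layers. It is topological, so it says nothing about rational equivalence; this limitation is pointed out for $W=x^r$ in \cite{PPZ1,PPZ2}. It also concerns only classes on $\M_{g,k}$, whereas the theories of non-maximal groups depend on the virtual cycle itself. Both issues are raised for $W=x^r$ in \cite[Section 2.5]{Pa}. The aim of this paper is to extend mirror symmetry to these two layers.

\subsection*{LG-LG mirror symmetry for algebraic cycles}
Let $\mu_r\subset G_{W^T}$ be a cyclic subgroup. Its action on the variables $y_i$ determines moduli spaces $\Sp_g$ of curves with an $r$-th root of a line bundle. A \emph{$\mu_r$-spin extension} of the Frobenius manifold of $W^T$ is a system of Chow classes on these spaces which has the expected codimension, satisfies the unit and gluing axioms, and is given by the primitive form in genus zero (Definition \ref{def:ext}). This notion involves only B-model data. For $r=1$ it is the Chow version of the property that characterizes the Saito-Givental theory in \cite{Te}.

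Dually there is a finite map $\Wb_{g,k}\to\Sp_g$. Let $\Psi$ be the mirror map of \cite{HPSV}, recalled in Theorem \ref{thm:HPSV}.

\begin{prop}\label{prop:A}
The normalized push-forwards $\Omega^{W,r}_g$ of the virtual cycles $\vc_g$, defined in \eqref{eq:OmegaW}, form a $\mu_r$-spin extension of the Frobenius manifold of $W^T$.
\end{prop}

Our main result says that the B-model determines them.

\begin{thm}\label{thm:main}
Let $W$ be any invertible polynomial.
\begin{enumerate}
\item For all $g,k$ and all $\phi_1,\dots,\phi_k\in\Jac(W^T)$,
$$\Lambda^W_{g,k}(\Psi\phi_1,\dots,\Psi\phi_k)=\Lambda^{\rm SG}_{g,k}(\phi_1,\dots,\phi_k)\quad\text{in }\CH^*(\M_{g,k})\otimes\C.$$
In particular all FJRW classes of $(W,G_W)$, narrow or broad, are tautological in the Chow ring.
\item Let $\mu_r\subset G_{W^T}$. Every $\mu_r$-spin extension of the Frobenius manifold of $W^T$ agrees with $\Omega^{W,r}$ over the curves of compact type. If $\mu_r$ acts freely on $\C^n\setminus\{0\}$, they agree over all stable curves.
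\end{enumerate}
\end{thm}

Integrating (1) against $\psi$-classes gives back $\mathscr A^{\rm FJRW}_W=\mathscr A^{\rm SG}_{W^T}$. Part (2) applies to the virtual cycle and to the other admissible groups.

\begin{cor}\label{cor:main}
Let $W=W_1+\dots+W_m$ be the decomposition into atomic polynomials.
\begin{enumerate}
\item Choose any $G_{W_j^T}$-spin extension of the Frobenius manifold of each $W_j^T$. The product of these extensions equals the virtual cycle on $\Wb_{g,k}$ over the curves of compact type. If no $W_j$ is a chain, it equals the virtual cycle on all of $\Wb_{g,k}$. The same holds, after pull-back, for the virtual cycle of $(W,G)$ with $G_W$-invariant insertions, for every admissible group $G$.
\item Suppose that $G$ is admissible and that its dual group $G^T$ acts freely on $\C^n\setminus\{0\}$, which is automatic for $n=2$. Then the FJRW classes of $(W,G)$ with $G_W$-invariant insertions are the restrictions of the unique $G^T$-spin extension to the component of trivial roots.
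\end{enumerate}
\end{cor}

Narrow insertions are always $G_W$-invariant. We do not determine the virtual cycle of a general chain outside the compact type locus; see Remark \ref{rmk:open}.

The proof of uniqueness does not use semisimplicity. We allow marked points to collide and to carry arbitrary polynomials in $y$. The relation $z\partial_i\phi+\phi\,\partial_iW^T=0$ of the Brieskorn lattice then becomes a \emph{Ward identity} between cycles in every genus. Because the motive $h^1$ of a curve is odd, the Ward identity reduces the difference of two extensions to one class of codimension zero, and that class vanishes at the boundary.

Several ideas are taken from elsewhere. The genus zero mirror theorem of \cite{HPSV} is an input, and Janda's theorems \cite{Ja1,Ja2} are what define $\Lambda^{\rm SG}$ in the Chow ring. Our axioms are modeled on \cite{JKV}. That a degree condition determines the push-forward of Witten's class was shown numerically in \cite{FSZ} and in cohomology in \cite{PPZ1}. The description of broad sectors by coordinate subspaces is due to Gu\'er\'e \cite{Gu}. Formula \eqref{eq:light} combines the perturbative equation of \cite{LLSS} with the shape of the wall-crossing formulas of \cite{CK,Zh}. The last step imitates the integration over fermionic zero modes in \cite{Va}, and uses the canonical linear system as in Deligne's letter on $\varepsilon$-factors \cite{De}.

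In Section \ref{sec:A} we set up the virtual cycle in the Chow ring and prove its gluing law. In Section \ref{sec:B} we define spin extensions and derive the Ward identities. In Section \ref{sec:mirror} we prove a reconstruction lemma and deduce the results above.

\section{A-model: FJRW-theory in the Chow ring}\label{sec:A}

\subsection{Conventions}
Chow groups have complex coefficients. Our moduli spaces have finite quotient singularities, so their Chow groups agree with their operational Chow rings \cite{Vi}. We say that a class \emph{vanishes on} a closed subset $Z$ if its pull-back to every smooth variety mapping into $Z$ is zero. We use two facts about operational classes \cite{Ki1}. Pull-back along a proper surjection $p:X'\to X$ is injective. If moreover $p$ is an isomorphism outside $Z\subset X$, then a class that vanishes on $p^{-1}(Z)$ is the pull-back of a class that vanishes on $Z$. We refer to the second fact as \emph{descent}.

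For a finite surjection $p$ we put $\Av_p=p_*/\deg p$, computed over each component of the target. We assume $k\geq1$ throughout; the case $k=0$ follows from the unit axiom.

\subsection{The virtual cycle}
Let $\rho_i\in G_W$ be the element whose phases form the $i$-th column of $(a_{ij})^{-1}$. The exponential grading element is $J=\prod\rho_i$. For $\gamma\in G_W$, let $W_\gamma$ be the restriction of $W$ to $\Fix(\gamma)$. The list of atomic types shows that $W_\gamma$ is invertible and that $G_W\to G_{W_\gamma}$ is onto.

A linear subspace of $\Fix(\gamma)$ on which $W$ vanishes has at most half the dimension, because $W_\gamma$ has an isolated singularity. Call it \emph{balanced} if it is a coordinate subspace of exactly half the dimension. The state space is $H_W=\bigoplus_\gamma H_\gamma$, and the Chern characters of the Koszul factorizations of the balanced subspaces form a basis of $H_\gamma$ \cite[Sections 1--2]{Gu}. We identify a balanced subspace with its basis vector.

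Fix $\bar\gamma=(\gamma_1,\dots,\gamma_k)$, and consider the function $W_{\bar\gamma}=\sum W_{\gamma_l}$ on $\Fix(\bar\gamma)=\prod\Fix(\gamma_l)$. The stack $\Wb_{g,k}(\bar\gamma)$ parametrizes orbicurves with line bundles $\mathscr L_j$ of monodromy $\bar\gamma$ and isomorphisms $\bigotimes_j\mathscr L_j^{a_{ij}}\cong\omega_{\log}$. It has a finite \'etale cover $\Wb^{\rm rig}_{g,k}(\bar\gamma)$ on which the bundles are rigidified at the markings, and $G_W^k$ acts by changing the rigidifications. Over this cover, \cite[Section 4.2]{PV} constructs
\begin{itemize}
\item a complex of vector bundles $\beta:\mathcal A\to\mathcal B$ representing $R\pi_*\bigoplus\mathscr L_j$;
\item a surjective evaluation map $\ev:\mathcal A\to\Fix(\bar\gamma)\otimes\cO$;
\item a Koszul matrix factorization $\mathbf K$ of $-W_{\bar\gamma}\circ\ev$ on the total space of $\mathcal A$, supported on the zero section.
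\end{itemize}
If $\mathcal F$ is a coherent sheaf on $\{W_{\bar\gamma}=0\}$, then $\mathbf K\otimes\ev^*\mathcal F$ is a $2$-periodic complex. Its cohomology sheaves $\mathcal H^0,\mathcal H^1$ are coherent over $\Wb^{\rm rig}_{g,k}(\bar\gamma)$. We set
\begin{equation}\label{eq:vc}
\vc_g(\mathcal F)=\operatorname{ch}(\mathcal H^0-\mathcal H^1)\,\frac{\operatorname{Td}(\mathcal B)}{\operatorname{Td}(\mathcal A)}\in\CH^*\big(\Wb^{\rm rig}_{g,k}(\bar\gamma)\big).
\end{equation}
This is the formula of \cite{PV}, with Chow-valued characteristic classes. For a disconnected curve we use the direct sum of the data, so that $\vc$ is multiplicative on exterior products of sheaves. The following properties hold.

\begin{enumerate}
\item[(A1)] $\vc_g$ is additive in $\mathcal F$, since $\ev$ is flat. If $E$ is a linear subspace with $W_{\bar\gamma}|_E\neq0$, then $\vc_g(\cO_E/W_{\bar\gamma})=0$. Indeed, a matrix factorization of a nonzerodivisor becomes exact modulo that element.
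\item[(A2)] If $W_{\bar\gamma}|_E=0$, then $\vc_g(\cO_E)$ is the localized top Chern class of $\mathcal B$ on $\ev^{-1}(E)$. It therefore has pure codimension $\operatorname{rk}\mathcal B-\operatorname{rk}\mathcal A+\operatorname{codim}E$. See \cite{PV01,Ch1} and \cite[Section 2]{KO}.
\item[(A3)] Adding a marking of type $J$ pulls $\vc_g$ back. The cycle of a sum of polynomials in disjoint variables is the product of the cycles of the summands. Both statements hold for the matrix factorizations themselves \cite[Sections 5.4, 5.8]{PV}.
\item[(A4)] Consider the map that glues two rigidified markings of types $\gamma,\gamma^{-1}$. It pulls $\vc_g(\mathcal F)$ back to $\vc(\mathcal F\boxtimes\cO_\Delta)$. Here $\Delta\subset\Fix(\gamma)^2$ is the graph of a diagonal square root of $J$ that changes the sign of $W$ \cite[Section 5.2]{PV}.
\end{enumerate}

For balanced subspaces $E_l$ we write $\vc_g(E_1,\dots,E_k)=\vc_g(\cO_{\prod E_l})$, and we extend this multilinearly to $H_W$. The class is $G_W^k$-invariant, so it lives on $\Wb_{g,k}(\bar\gamma)$. By (A2) and Riemann-Roch its codimension is $(g-1)\hat c_W+\sum\deg E_l$, where $\hat c_W$ is the central charge. The FJRW class is
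$$\Lambda^W_{g,k}=|G_W|^g\Av(\vc_g)\in\CH^*(\M_{g,k}).$$
The pairing $\eta(\alpha,\alpha')=\Lambda^W_{0,3}(\alpha,\alpha',\mathbf 1_J)$ is nondegenerate \cite{PV}.

\subsection{The gluing law}
In cohomology one expands $\Delta$ by the K\"unneth formula. The next lemma takes its place.

\begin{lem}\label{lem:K}
Let $F$ be an invertible polynomial and $Z=\{F=0\}$. The $G_F$-invariant part of the rational Grothendieck group of coherent sheaves on $Z$ is spanned by the sheaves $\cO_E/F$, where $E$ runs over the coordinate subspaces.
\end{lem}

\begin{proof}
Let $E^\circ\subset E$ be the open torus. By the localization sequence, it suffices to show that the invariant part for $Z\cap E^\circ$ is spanned by the structure sheaf. The image of $G_F$ in $E^\circ$ acts freely, so this invariant part is the rational Grothendieck group of $(Z\cap E^\circ)/G_F$.

The monomials of $F$ form a basis of the lattice of $G_F$-invariant Laurent monomials. Hence those that are nonzero on $E$, say $t_1,\dots,t_j$, are part of a system of coordinates on the torus $E^\circ/G_F$. The quotient in question is the locus $t_1+\dots+t_j=0$ in this torus. It is an open subset of an affine space, and the claim follows.
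\end{proof}

\begin{prop}\label{prop:glue}
Pull back $\vc_g(E_1,\dots,E_k)$ along the gluing map of {\rm(A4)}, and average over the rigidifications at the two branches. The result is
$$\sum_{E,E'}\eta^{E,E'}\,\vc(E_1,\dots,E_k,E,E'),$$
where $E,E'$ run over the bases of $H_\gamma,H_{\gamma^{-1}}$.
\end{prop}

\begin{proof}
Averaging replaces $\cO_\Delta$ by its average over $G_W\times G_W$. Apply Lemma \ref{lem:K} to $F=W_\gamma(x)+W_\gamma(x')$. By (A1), only the coordinate subspaces on which $F$ vanishes contribute. By (A2), those of dimension less than $\dim\Delta$ contribute in a codimension higher than that of the class being computed, so they can be dropped. The others are the products $E\times E'$ of balanced subspaces.

This gives the formula with constants $C^{E,E'}$ that do not depend on the curve. Apply it at a boundary point of $\M_{0,4}$, with one insertion $\mathbf 1_J$ on each side. By (A3) we get $\eta=\eta C\eta$, so $C=\eta^{-1}$.
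\end{proof}

\section{B-model: primitive forms and Ward identities}\label{sec:B}

In this section $f\in\C[y_1,\dots,y_n]$ is any weighted homogeneous polynomial of degree one with an isolated critical point. We put $d_i=\deg y_i$ and $\hat c=\sum(1-2d_i)$. We fix a faithful action $y_i\mapsto h^{w_i}y_i$ of $\mu_r$ that preserves $f$, and put $s=\sum w_i$. The \emph{charge} of a monomial $y^m$ is $\sum m_iw_i\in\Z/r$. Insertions are always assumed to have a degree and a charge, and formulas are extended linearly.

\subsection{Good sections and genus zero classes}
We use the polynomial Brieskorn lattice
$$\mathcal H_f^{(0)}=\C[y,z]\Big/\sum_i(z\partial_i+\partial_if)\,\C[y,z],\qquad\deg z=1.$$
A \emph{good section} is a graded subspace $V\cong\Jac(f)$ with $\mathcal H_f^{(0)}=V[z]$, on which the higher residue pairing takes values in $z^n\C$. We fix a $\mu_r$-invariant good section, a nonzero multiple $\eta$ of the residue pairing, and dual bases $e_\alpha,e^\alpha$ of $V$. The associated primitive form gives a Frobenius manifold, and hence classes $\Lambda^f_{0,k}:V^{\otimes k}\to\CH^*(\M_{0,k})$. We write $\langle\cdots\rangle_0$ for their integrals. By equivariance they vanish unless the total charge is $-2s$.

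We shall use the genus zero part of the mirror theorem, in the following form.

\begin{thm}[\cite{HPSV}]\label{thm:HPSV}
Let $f=W^T$, and let $V$ be the good section spanned by the standard monomial basis of \cite{HLSW}. For a suitable scale of $\eta$ there is a degree preserving isomorphism $\Psi:V\to H_W$ that takes $\Lambda^f_{0,k}$ to $\Lambda^W_{0,k}$ for all $k$. It sends $1$ to $\mathbf 1_J$, and a basis monomial $y^m$ into the sector $J\prod\rho_i^{m_i}$.
\end{thm}

Conventions for the A-model differ in the literature by rescaling the basis and by a sign $(-1)^D$ in codimension $D$. As $D$ is the sum of $(g-1)\hat c$ and the degrees of the insertions, this sign is absorbed by rescaling $\eta$ and $\Psi$; compare \cite[Section 4.1]{LLSS}.

For polynomials $\phi_l\in\C[y]$ indexed by a nonempty set $I$, expand in $V[z,z^{-1}]$:
\begin{equation}\label{eq:tI}
z^{1-|I|}\prod_{l\in I}\phi_l=\bt_I(z)+\bu_I\,z^{-1}+O(z^{-2}),\qquad\bt_I\in V[z],\quad\bu_I\in V.
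\end{equation}

\begin{lem}\label{lem:cone}
We have
$$\bu_I=\sum_R\sum_\alpha\big\langle(\bt_{I'}(-\psi))_{I'\in R},\,e_\alpha\big\rangle_0\,e^\alpha,$$
where $R$ runs over the partitions of $I$ into at least two blocks.
\end{lem}

\begin{proof}
Put $t=\sum\epsilon_l\phi_l$ with $\epsilon_l^2=0$. By versality, a coordinate change that is the identity modulo the $\epsilon_l$ turns $f+t$ into a member $F$ of the universal unfolding, with nilpotent flat coordinates $\tau$. Such a change acts trivially on twisted de Rham classes, by Cartan's formula. Hence $e^{t/z}\in e^{(F-f)/z}\mathcal H_F^{(0)}$.

By \cite[Section 3.2]{LLSS}, this module is spanned over $\C[z]$ by the first derivatives of the $J$-function at $\tau$. It is thus a tangent space of Givental's Lagrangian cone, written with the sign of $z$ reversed. The cone contains $z$ times each tangent space \cite{Gi2}, so $ze^{t/z}$ lies on it. Write $ze^{t/z}=z+\bt(z)+\bu z^{-1}+\cdots$. The definition of the cone gives
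$$\bu=\sum_{m\geq2}\sum_\alpha\frac1{m!}\langle\bt(-\psi),\dots,\bt(-\psi),e_\alpha\rangle_0\,e^\alpha.$$
Now take the coefficient of $\prod\epsilon_l$.
\end{proof}

\subsection{Spin extensions}
Let $\bar c=(c_1,\dots,c_k)$ be charges. The isomorphism classes of $r$-th roots of $\omega^{s}(-\sum c_lp_l)$ form a finite \'etale cover of $\mathcal M_{g,k}$. It has degree $r^{2g}$ if $\sum c_l\equiv(2g-2)s$, and is empty otherwise. It depends only on the $c_l$ modulo $r$. Let $\Sp_g(\bar c)$ be the normalization of $\M_{g,k}$ in this cover. It has the same coarse space as the stack of roots on twisted curves \cite{Ch2}.

Consider one of the maps $\M_\Gamma\to\M_{g,k}$ that glue two markings. Let $\mathcal D$ be the normalization of the reduced fiber product of $\M_\Gamma$ and $\Sp_g(\bar c)$. Pulling the root back to the two branches gives a finite map $\nu$ from $\mathcal D$ to the union of the spaces of roots over $\M_\Gamma$ with charges $c_++c_-=-2s$ at the branches. The fibers of $\nu$ are the ways of gluing the root. For a separating node there is only one.

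\begin{defn}\label{def:ext}
A \emph{$\mu_r$-spin extension} of the Frobenius manifold of $f$ is a system of classes $\Omega_g(\phi_1,\dots,\phi_k)\in\CH^*(\Sp_g(\bar c))$, for $\phi_l\in V$ of charge $c_l$, which is multilinear, equivariant under permutations, and satisfies:
\begin{enumerate}
\item[(S1)] $\Omega_0=\Lambda^f_0$;
\item[(S2)] $\Omega_g(\phi_1,\dots,\phi_k)$ has pure codimension $(g-1)\hat c+\sum\deg\phi_l$;
\item[(S3)] $\Omega_g(1,\phi_1,\dots,\phi_k)$ is the pull-back of $\Omega_g(\phi_1,\dots,\phi_k)$;
\item[(S4)] $\Av_\nu\big(\Omega_g(\phi_1,\dots,\phi_k)|_{\mathcal D}\big)=\sum_\alpha\Omega_\Gamma(\phi_1,\dots,\phi_k,e_\alpha,e^\alpha)$.
\end{enumerate}
Here $\Omega_\Gamma$ is $\Omega_{g-1}$ for a nonseparating node, and $\Omega_{g_1}\times\Omega_{g_2}$ for a separating one.
\end{defn}

For $r=1$ and $f=W^T$ there is an explicit extension. At a semisimple point $\tau$, let $\Lambda^{{\rm SG},\tau}$ be Givental's graph sum. It is obtained by applying the homogeneous $R$-matrix to the topological field theory at $\tau$ \cite[Section 2]{PPZ1}. We read it in the tautological Chow ring, which is finite dimensional. It satisfies (S3) and (S4) there; see \cite[Section 1]{Pa}.

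Janda \cite{Ja2} proved that, for a convergent and generically semisimple cohomological field theory, the poles of the graph sum along the non-semisimple locus lie in the span of Pixton's relations. He also proved that these relations hold in the Chow ring \cite{Ja1}. For $W^T$, the required convergent theory exists by \cite{HPSV,Te,Mi}. Hence $\Lambda^{{\rm SG},\tau}$ is holomorphic at $\tau=0$, and we define
$$\Lambda^{\rm SG}_{g,k}=\lim_{\tau\to0}\Lambda^{{\rm SG},\tau}_{g,k}\in\CH^*(\M_{g,k}).$$
The limit satisfies (S1), (S3) and (S4) by continuity. The codimension $j$ part of the graph sum is weighted homogeneous in $\tau$, of degree $(g-1)\hat c+\sum\deg\phi_l-j$. This gives (S2). So $\Lambda^{\rm SG}$ is a $\mu_1$-spin extension.

\subsection{The Ward identities}\label{sec:ward}
Fix $g\geq1$, and let $\Theta$ be the difference of the genus $g$ parts of two spin extensions. It satisfies (S2) and (S3). It also satisfies (S4) on the divisors $D_R$ where the markings in $R$ lie on a rational tail, with $\Lambda^f_0$ on the tail.

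Let $\M^{\lt}_{g,k}$ be Hassett's space with $k$ points of very small weight \cite{Ha}. The points are smooth points of the curve, they may coincide, and there are no rational tails. The cover of roots extends to an \'etale cover of the whole locus of smooth curves. Let $\Sp^{\lt}_g(\bar c)$ be the corresponding normalization, and let $\varpi:\Sp_g\to\Sp^{\lt}_g$ be the contraction of rational tails.

For a partition $P$ of the markings, let $\Delta_P$ be the inclusion of the locus where the points of each block coincide. It is again a space $\Sp^{\lt}_g$, with the charges in each block added. For \emph{arbitrary} polynomials $\phi_l\in\C[y]$ we define
\begin{equation}\label{eq:light}
\Theta^{\lt}(\phi_1,\dots,\phi_k)=\sum_P\Delta_{P*}\,\varpi_*\,\Theta\big((\bt_I(-\psi_I))_{I\in P}\big).
\end{equation}
It has codimension $(g-1)\hat c+\sum\deg\phi_l$.

\begin{prop}\label{prop:ward}
The classes $\Theta^{\lt}$ have the following properties.
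\begin{enumerate}
\item $\Theta^{\lt}(1,\phi_1,\dots,\phi_k)$ is the pull-back of $\Theta^{\lt}(\phi_1,\dots,\phi_k)$.
\item $\Delta_{12}^*\Theta^{\lt}(\phi_1,\phi_2,\dots,\phi_k)=\Theta^{\lt}(\phi_1\phi_2,\phi_3,\dots,\phi_k)$.
\item With $\partial_if$ placed at the marking $0$,
$$\Theta^{\lt}(\partial_if,\phi_1,\dots,\phi_k)+\sum_{l=1}^k\Delta_{0l*}\,\Theta^{\lt}(\phi_1,\dots,\partial_i\phi_l,\dots,\phi_k)=0.$$
\item If all $\Theta^{\lt}$ are zero, then $\Theta=0$. The same holds over the curves of compact type.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\pi$ forget the marking $0$, which carries $1$. By \eqref{eq:tI}, $\bt_{I\cup\{0\}}$ is the polynomial part of $\bt_I/z$. We also have $\psi_I^m=\pi^*\psi_I^m+D_{\{0,I\}}\,\pi^*\psi_I^{m-1}$. So by (S3), the term of a partition $P\cup\{\{0\}\}$ is the pull-back of the term of $P$, minus the terms of the partitions obtained by adding $0$ to a block of $P$. Summing over all partitions gives (1).

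(2) Let $\bar\psi$ denote the cotangent classes on $\M^{\lt}$. On the space with markings indexed by $P$,
$$\varpi^*\bar\psi_I=\psi_I-\sum_{R\ni I}D_R,\qquad\varpi^*\Delta_{I_1I_2}=\sum_{R\ni I_1,I_2}D_R,$$
where $R\subset P$ and $|R|\geq2$. Suppose that $1$ and $2$ lie in the same block $I$ of $P$. Then $\Delta_{12}^*$ multiplies the term of $P$ by $-\bar\psi_I$, that is, by $-\psi_I+\sum_{R\ni I}D_R$. If they lie in different blocks $I_1,I_2$, it intersects the term with $\sum_{R\ni I_1,I_2}D_R$.

In both cases $R$ runs over the subsets of $P$ whose union $I$ contains $1$ and $2$. Pushing forward from $D_R$ integrates over the rational tail. By (S4) and Lemma \ref{lem:cone}, the sum over all partitions $R$ of a fixed $I$ produces the insertion $\bu_I$ at one marking. The total insertion at the block $I\ni1,2$ is therefore $z\bt_I(z)+\bu_I$, evaluated at $z=-\psi_I$. This is the polynomial part of $z^{2-|I|}\prod_{l\in I}\phi_l$, which is the insertion on the right side of (2).

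(3) In $\mathcal H_f^{(0)}$ we have $\partial_if=0$ and
$$z^{-|I|}\,\partial_if\prod_{l\in I}\phi_l=-z^{1-|I|}\,\partial_i\prod_{l\in I}\phi_l.$$
Apply this to the block containing $0$, and use the Leibniz rule.

(4) Every element of $V$ is represented by a polynomial in $y$, since Euler's formula makes $z\phi$ a multiple of $f\phi$ in $\mathcal H_f^{(0)}$. We argue by induction on $k$. By (S4), the class $\Theta(\phi_1,\dots,\phi_k)$ vanishes on every $D_R$. By descent it is the pull-back of its image under $\varpi_*$. That image is the only term of \eqref{eq:light} that is not zero by induction, so it is zero too.
\end{proof}

\section{Mirror symmetry for virtual cycles}\label{sec:mirror}

\subsection{Proof of the main results}
The main results rest on the following statement, proved in Sections \ref{sec:fourier}--\ref{sec:solve}.

\begin{lem}[Reconstruction Lemma]\label{lem:rec}
Let $f$, $\mu_r$, $V$ and $\eta$ be as in Section \ref{sec:B}. Any two $\mu_r$-spin extensions agree over the curves of compact type. If $\mu_r$ acts freely on $\C^n\setminus\{0\}$, they are equal.
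\end{lem}

Now let $f=W^T$. Since $\mu_r$ preserves $f$, the numbers $b_j=\frac1r\sum_ia_{ij}w_i$ are integers. On a $W$-curve, the bundle $\bigotimes\mathscr L_j^{b_j}$ is an $r$-th root of $\omega_{\log}^s$. The corresponding character $G_W\to\mu_r$ sends $\rho_i$ to $\exp(2\pi\sqrt{-1}\,w_i/r)$. It is onto; let $G'$ be its kernel. If $\phi$ has charge $c$, this character has phase $(s+c)/r$ on the sectors containing $\Psi\phi$. We thus get finite maps $\Wb_{g,k}(\bar\gamma)\to\Sp_g(\bar c)$, and we put
\begin{equation}\label{eq:OmegaW}
\Omega^{W,r}_g(\phi_1,\dots,\phi_k)=|G'|^g\Av\big(\vc_g(\Psi\phi_1,\dots,\Psi\phi_k)\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Theorem \ref{thm:HPSV} gives (S1), while (A2) and (A3) give (S2) and (S3). On a twisted curve $\mathscr C$ whose nodes have sufficiently divisible order, the $W$-structures above a given root form a torsor under $H^1(\mathscr C,G')$ \cite{Ch2}. The operator $\Av$ is the mean over this torsor. At a separating node the monodromy $\gamma$ is determined. At a nonseparating node it is equidistributed in a coset of $G'$. This contributes a factor $1/|G'|$, which turns $|G'|^g$ into $|G'|^{g-1}$. In both cases, averaging over the gluings of the root completes the average over all gluings of the $W$-structure. So (S4) follows from Proposition \ref{prop:glue}.
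\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (2) follows from Proposition \ref{prop:A} and Lemma \ref{lem:rec}. The trivial group acts freely, $\Omega^{W,1}=\Lambda^W\circ\Psi$, and $\Lambda^{\rm SG}$ is a $\mu_1$-spin extension. This gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) For an atomic $W$, a symmetry of $W^T$ is determined by one suitable coordinate, so $G_{W^T}$ is cyclic. For a Fermat or loop polynomial it is determined by any coordinate, so the action is free. Take $\mu_r=G_{W^T}$. Since $|G_W|=|G_{W^T}|$, the group $G'$ is trivial and $\Omega^{W,r}$ is the virtual cycle itself. For sums we use (A3). Finally, the construction \eqref{eq:vc} depends only on the bundles $\mathscr L_j$ with their $W$-structure. So the cycle of $(W,G)$ with balanced insertions is pulled back from $\Wb_{g,k}$.

(2) A diagonal group that acts freely is cyclic, and every finite diagonal subgroup of $SL_2$ acts freely. Take $\mu_r=G^T$. Then $G'=G$, and $s\equiv0$ because $J\in G$. The insertions in the sectors of $G$ have charge zero. The $(W,G)$-structures are the $W$-structures above the trivial root. On that component, \eqref{eq:OmegaW} is the definition of the FJRW class of $(W,G)$.
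\end{proof}

\subsection{Fourier coefficients}\label{sec:fourier}
We prove Lemma \ref{lem:rec} by induction on the genus, starting from (S1). Fix $g\geq1$, and keep the notation of Section \ref{sec:ward}.

Let $B$ be a connected scheme, finite and \'etale over $\mathcal M_{g,1}$, with universal curve $C$ and section $o$. We choose it so that $A=\Pic^0(C)[r]$ is a constant group and $\omega(-(2g-2)o)$ has an $r$-th root $L_0$. Let $\widehat C\to C$ be the \'etale $A$-cover whose points $\hat p$ above $p$ are the $r$-th roots $N_{\hat p}$ of $\cO(o-p)$. We enlarge $B$ by level three structures on $C$ and $\widehat C$. The normalization $\overline B$ of $\M_{g,1}$ in $B$ is then a projective variety, over which $\widehat C$ extends to an admissible cover.

Each node $e$ of $C$ has a local monodromy $N_e\in A$, defined up to inversion. It is trivial if $e$ is separating. Otherwise it is the torsion point given by the vanishing cycle, so it generates the group that changes the gluing of a root at $e$.

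Let $X_k$ be the normalization of $\M^{\lt}_{g,k+1}$ in the fiber power $\widehat C^k$ over $B$; the extra marking is $o$. Suppose that $(2g-2)s-\sum c_l=rm$ with $m\in\Z$. For $N\in A$, the root
$$N\otimes L_0^{s}\otimes\bigotimes_lN_{\hat p_l}^{c_l}\otimes\cO(m\,o)$$
defines a finite map $\lambda_N:X_k\to\Sp^{\lt}_g(0,\bar c)$. These maps are jointly surjective. For a character $Q:A\to\mu_r$ we set
$$\Theta_Q(\phi_1,\dots,\phi_k)=\sum_{N\in A}Q(N)^{-1}\lambda_N^*\Theta^{\lt}(1,\phi_1,\dots,\phi_k),\qquad k\geq0,$$
and we set $\Theta_Q=0$ if there is no such $m$. The deck transformation $N$ at the $l$-th point multiplies this class by $Q(N)^{c_l}$.

Parts (1) and (2) of Proposition \ref{prop:ward} hold for $\Theta_Q$, with the diagonal $\hat p_1=\hat p_2$. So all the classes $\Theta_Q$ are obtained by pull-back from those with \emph{linear} insertions $y_i$. For linear insertions, part (3) becomes
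\begin{equation}\label{eq:wardQ}
\Theta_Q(\partial_if,y_{i_1},\dots,y_{i_k})+\sum_{l:\,i_l=i}\delta_i(\hat p_0,\hat p_l)\cdot\Theta_Q\big((y_{i_j})_{j\neq l}\big)=0,
\end{equation}
where $\delta_i(\hat p_0,\hat p_l)=\sum_NQ(N)^{-w_i}[\hat p_0=N\hat p_l]$. We divide all integrals over $\widehat C$ by $|A|$. Then $\delta_i$ is the kernel of the projector onto the $Q^{w_i}$-eigenspace.

Fix $Q$. Call a node $e$ \emph{untwisted} if $Q(N_e)=1$. We define an open set $U\subset\overline B$ as follows. If $\mu_r$ acts freely, then $U=\overline B$. Otherwise $U$ is the compact type locus for $g\geq2$, and the locus where all nodes are untwisted for $g=1$. By Fourier inversion and Proposition \ref{prop:ward}(4), it suffices to prove that every $\Theta_Q$ is zero over $U$. From now on everything is restricted to $U$.

\begin{lem}\label{lem:untw}
The set of points of $U$ whose curve has an untwisted node is nonempty, and every $\Theta_Q$ vanishes on its preimage in $X_k$.
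\end{lem}

\begin{proof}
For $g\geq2$, separating nodes are untwisted. For $g=1$, the homomorphism $H_1(C,\Z)\to\mu_r$ defined by $Q$ has a primitive vector in its kernel, and we pinch the corresponding simple closed curve.

The preimage is a union of boundary divisors of $X_k$ whose general curve has a single, untwisted node. This node does not cut off a rational tail. So the right side of (S4) involves only smaller genera, and $\Av_\nu(\Theta|_{\mathcal D})=0$ over the part of the boundary in question, by induction. The maps $\varpi$ and $\Delta_P$ are transverse to this boundary and do not affect the gluing at the node. Hence the average of $\Theta^{\lt}$ over the gluings is zero as well. As $N$ runs through a coset of $\langle N_e\rangle$, the maps $\lambda_N$ run uniformly through the gluings, while $Q(N)$ is constant. So each coset contributes zero to $\Theta_Q$.
\end{proof}

\subsection{Classes that vanish on the boundary}\label{sec:K}
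Let $\Sigma$ be a smooth, connected, dense open subset of a quasi-projective variety $\Sigma'$. For $X$ smooth and quasi-projective over $\Sigma$, choose a smooth variety $\overline X$, projective over $\Sigma'$, that contains $X$ as a dense open subset. We put
$$K^d(X)=\{x\in\CH^d(\overline X):x\text{ vanishes on }\overline X\setminus X\}.$$
By descent this does not depend on $\overline X$, and one may also use operational classes on a singular compactification. If $X^\circ\subset X$ is dense and open, then $K^d(X^\circ)\subset K^d(X)$.

A cycle $\Gamma$ on $\overline X\times_{\Sigma'}\overline Y$ sends $x\in K^*(X)$ to $\mathrm{pr}_{2*}(\mathrm{pr}_1^*x\cap\Gamma)$. Cycles lying over $\overline X\setminus X$ act by zero. By excision,
\begin{equation}\label{eq:principle}
\text{the result depends only on the class of $\Gamma$ in $\CH_*(X\times_{\Sigma'}\overline Y)$.}
\end{equation}
Suppose that $X$ and $Y$ are projective over $\Sigma$. Then the result lies in $K^*(Y)$, because the refined restriction of $\Gamma$ to the boundary of $\overline Y$ is supported over the boundary of $\overline X$. Thus $K^*$ is an additive functor on the category of relative Chow motives over $\Sigma$.

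For the Lefschetz motive $\Lef$ we have $K^d(\Lef^e)=K^{d-e}(\Sigma)$. Moreover $K^d(\Sigma)=0$ for $d<0$, and $K^0(\Sigma)\subset\C$. If $\Sigma\neq\Sigma'$, then $K^0(\Sigma)=0$.

\subsection{Solving the Ward identities}\label{sec:solve}
Stratify $U$ and $X_k$ by the topological type of the curve, taking connected components. The strata are smooth. We show by induction on $\dim\Sigma$ that all $\Theta_Q$ vanish over the closure $\Sigma'$ of each stratum $\Sigma$ of $U$.

By Lemma \ref{lem:untw} we may assume that the curves over $\Sigma$ have no untwisted node. So either $\Sigma=B$, or the action is free and $Q(N_e)^{w_i}\neq1$ for all nodes $e$ and all $i$. Let $\widetilde C\to\Sigma$ be the normalization of $\widehat C$. It is a smooth projective curve, possibly with disconnected fibers.

\medskip
\noindent\emph{Step 1: the classes lie in $K^*(\widetilde C^k)$.}
For $\Sigma=B$ this is the induction hypothesis. Otherwise, the part of $X_k$ over $\Sigma$ consists of a dense open subset of $\widetilde C^k$ and of \emph{bubble strata}. On a bubble stratum, some point $p_l$ lies on a rational bridge inserted at a node $e$.

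Let $x$ be a class $\Theta_Q$ with linear insertions. We claim that $x$ vanishes on the closure of each bubble stratum $Z$. By induction on $\dim Z$, it defines an element of $K^*(Z)$. Rotate $p_l$ on its bridge while fixing the other points. This lifts to an action on $Z$ of a connected finite cover of $\mathbb G_m$, and a full turn acts as the deck transformation $N_e$ at $\hat p_l$. The graphs of any two elements of $\mathbb G_m$ are rationally equivalent. By \eqref{eq:principle}, $N_e$ acts trivially on $K^*(Z)$. But it multiplies $x$ by $Q(N_e)^{w_{i_l}}\neq1$. This proves the claim.

So $x\in K^*(\widetilde C^k)$. The identity \eqref{eq:wardQ} holds in $K^*(\widetilde C^{k+1})$, as one sees by restricting it to the closure of the open part and pushing forward.

\medskip
\noindent\emph{Step 2: the odd motives.}
Call $i$ \emph{neutral} if $Q^{w_i}=1$. This can only happen for $\Sigma=B$. For neutral $i$, the $Q^{w_i}$-eigenmotive of $\widetilde C$ is
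$$h(C)=\mathbf 1\oplus h^1(C)\oplus\Lef,$$
split by the section $o$. We put $M_i=h^1(C)$ and $r_i=2g$.

For other $i$, let $M_i$ be the whole eigenmotive. The character is nontrivial on the stabilizer of each component of a fiber, so $M_i$ is a summand of $h^1(\widetilde C)$. An Euler characteristic count shows that its cohomology has rank $r_i=2g-2$. We claim that for every $i$,
\begin{equation}\label{eq:top}
\Sym^{r_i+1}M_i=0,\qquad\Sym^{r_i}M_i\cong\Lef^{r_i/2}.
\end{equation}

The motive $h^1$ of a relative curve is that of its Jacobian, and its $j$-th symmetric power is $h^j$ of the Jacobian \cite{Ku}. This proves \eqref{eq:top} for neutral $i$. It also shows that every $M_i$ is oddly finite dimensional. Therefore $\Sym^{r_i+1}M_i=0$, and $\Sym^{r_i}M_i$ is invertible, hence indecomposable; see \cite{Ki2} and \cite[Section 9]{AK}. It remains to split off $\Lef^{g-1}$ when $i$ is not neutral.

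For $N\in A$, let $Z_N\subset X_{2g-2}$ be the closure of the locus of smooth curves with $L_0\otimes\big(\bigotimes_l N_{\hat p_l}\big)\cong N$. Put
$$\kappa_i^{\pm}=\sum_NQ(N)^{\pm w_i}[Z_N]\in\CH^{g-1}(X_{2g-2});$$
for $g=1$ put $\kappa_i^\pm=1$. These classes are symmetric, and have eigencharacter $Q^{\pm w_i}$ at each point. On a smooth fiber the $Z_N$ are disjoint, and their union is the preimage of the canonical system $\mathbb P^{g-1}\subset\Sym^{2g-2}C$. The normal bundle of this $\mathbb P^{g-1}$ is $\Omega^1(1)$, so its self-intersection is $(-1)^{g-1}$. Hence $\kappa_i^+\kappa_i^-$ has nonzero degree on a smooth fiber.

The map $X_k\to\overline B$ is smooth on a dense open subset of every fiber. So the degree of a class on the fibers is constant on $\overline B$. Step 1, applied with $\Sigma'=\Sigma$, shows that the $\kappa_i^\pm$ descend to $\widetilde C^{2g-2}$. There they give morphisms $\Lef^{g-1}\to\Sym^{2g-2}M_i\to\Lef^{g-1}$ with nonzero composite. This proves \eqref{eq:top}.

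\medskip
\noindent\emph{Step 3: reduction to the top odd degree.}
We decompose each class with linear insertions at each of its points, which we record by writing
\begin{equation}\label{eq:modes}
y_i=u_i+\xi_i+v_i\,[o]\quad(i\text{ neutral}),\qquad y_i=\xi_i\quad(\text{otherwise}).
\end{equation}
Here $\xi_i$ stands for the component in $M_i$, while $u_i$ and $v_i$ stand for the coefficients of $1$ and of $[o]$. For a monomial $P$ in $u,v$ and $m\in\Z_{\geq0}^n$, let
$$\theta(P,m)\in K^*\Big(\bigotimes_i\Sym^{m_i}M_i\Big)$$
be the component with $m_i$ points of type $\xi_i$ and with the other points as listed by $P$. We extend $\theta$ linearly in $P$. By \eqref{eq:top}, it is zero unless $m_i\leq r_i$ for all $i$. By Proposition \ref{prop:ward}(2), a polynomial insertion is computed by substituting \eqref{eq:modes} and restricting to a diagonal.

Let $m^{\rm top}=(r_1,\dots,r_n)$. We claim that if $\theta(P,m^{\rm top})=0$ for all $P$, then $\theta=0$. Use descending induction on $|m|=\sum m_i$, and choose $i$ with $m_i<r_i$. Consider the component of \eqref{eq:wardQ} that is odd at $\hat p_0$, and whose other points are those of $\theta(P,m)$ together with one more point $\hat p$ of type $\xi_i$. The first term is built from components with more than $|m|$ odd points, so it is zero.

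There remain $m_i+1$ terms. Each is the kernel of the projector onto $M_i$ times $\theta(P,m)$. Set $\hat p_0=\hat p$ and integrate over this point. The term in which the kernel joins $\hat p_0$ to $\hat p$ produces the Lefschetz number $-r_i$ of the projector. Each of the other $m_i$ terms gives back $\theta(P,m)$. Thus
$$(m_i-r_i)\,\theta(P,m)=0,$$
and the claim follows.

\medskip
\noindent\emph{Step 4: the top degree over a nodal stratum.}
Here no index is neutral, so the only top component is the class $x$ in which each $y_i$ is inserted $2g-2$ times. By (S2) its codimension is
$$(g-1)\hat c+(2g-2)\sum d_i=n(g-1).$$
So $x\in K^{n(g-1)}(\Lef^{n(g-1)})=K^0(\Sigma)$ is a number. Under the isomorphism of Step 2, this number is the degree of $x\prod_i\kappa_i^-$ on a fiber. That degree is constant on $\overline B$, and by Lemma \ref{lem:untw} it is zero at some point. Hence $x=0$.

\medskip
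\noindent\emph{Step 5: the top degree over $\Sigma=B$.}
In this step, sums run over the neutral indices. Let $f_0$ be obtained from $f$ by setting the other variables to zero, and let $\hat c_0=\sum(1-2d_i)$. Assign the weights $\wt u_i=d_i$ and $\wt v_i=d_i-1$. By (S2) and \eqref{eq:top}, for homogeneous $P$ we have
$$T(P):=\theta(P,m^{\rm top})\in K^{\wt P-\hat c_0}(B).$$
Since $B\neq U$, this is zero unless $\wt P-\hat c_0$ is a positive integer. We use induction on that integer.

Let $\psi$ be the cotangent class at $o$. Then $[o]^2=-\psi[o]$, and the even part of the diagonal of $C$ is $[o]\times1+1\times[o]+\psi$. Apply \eqref{eq:wardQ} for a neutral $i$, with $m^{\rm top}$ odd points and with further points listed by $P'$. Every term of $\partial_if$ that contains some $\xi_j$ exceeds the top degree and drops out. The coefficients of $1$ and of $[o]$ at $\hat p_0$ give, with $S=\sum v_j\,\partial_jf_0(u)$,
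\begin{equation}\label{eq:uv}
T\Big(\frac{\partial S}{\partial v_i}P'+\frac{\partial P'}{\partial v_i}\Big)\equiv0,\qquad
T\Big(\frac{\partial S}{\partial u_i}P'+\frac{\partial P'}{\partial u_i}\Big)\equiv0.
\end{equation}
The congruences are modulo terms $\psi^jT(P'')$ with $j\geq1$. In such a term the weight of $P''$ is lower by $j$, so the term is zero by induction.

Take $P'=(d_i-1)v_iP$ in the first identity and $P'=d_iu_iP$ in the second, and add them over all $i$. Since $S$ has weight zero, Euler's formula leaves
$$\Big(\wt P+\sum(2d_i-1)\Big)T(P)=(\wt P-\hat c_0)\,T(P)=0.$$
So $T(P)=0$.

Steps 3--5 show that every $\Theta_Q$ vanishes over $\Sigma'$. For $\Sigma=B$ this says that $\Theta_Q=0$ over $U$, and Lemma \ref{lem:rec} is proved.\qed

\subsection{The remaining cases}

\begin{rmk}\label{rmk:open}
\begin{enumerate}
\item For a chain, a nontrivial element $h\in G_{W^T}$ may fix some of the variables. At a node with $Q(N_e)=h$, Lemma \ref{lem:untw} and Step 1 both fail to apply. One should need the Brieskorn lattice of $W^T|_{\Fix(h)}$ as further input there, and we have not carried this out. This restriction does not affect Theorem \ref{thm:main}(1).
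\item For $G\neq G_W$, we say nothing about broad insertions that are not $G_W$-invariant. They correspond to the twisted sectors of the B-model.
\item For $r=1$ the B-model classes are given by Givental's formula. For $r>1$ they are characterized by Definition \ref{def:ext}, and their existence comes from the A-model.
\end{enumerate}
\end{rmk}

\end{document}
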